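\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\dv}{div}

\title{Acute triangulations and discrete maximum principles for nonlinear elliptic problems on Riemannian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Discrete maximum principles (DMPs) for nonlinear finite element problems are commonly derived for uniformly acute meshes. Beyond dimension two, such meshes have been available only in a few special geometries. We prove that every compact Riemannian three-manifold, with or without boundary, has arbitrarily fine quasi-uniform triangulations whose dihedral angles are at most $\pi/2-\eta$, where $\eta>0$ is an absolute constant. Moreover, every uniformly acute family of boundary meshes extends to a uniformly acute family in the interior. Together with a known obstruction, this shows that a compact manifold has uniformly acute families exactly when its dimension is at most three. DMPs for the standard linear finite element method follow on all such manifolds with boundary, and for variable anisotropic diffusion on all smooth bounded domains in $\R^3$.

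\smallskip\noindent
\emph{Keywords:} discrete maximum principle; acute triangulation; Riemannian manifold; surface finite element method; nonlinear elliptic problem.
\end{abstract}

\section{Introduction}

Under sign conditions on the data, the solution of a second order elliptic equation on a manifold $S$ is bounded by its boundary values, typically in the form
\begin{equation}\label{mp}
\max_S u\le\max\{0,\max_{\partial S}u\}.
\end{equation}
A numerical method satisfies a discrete maximum principle (DMP) if its solutions inherit such bounds. Since the work of Ciarlet and Raviart \cite{CR}, the usual route to a DMP for linear finite elements has been a condition on the dihedral angles of the mesh. In the presence of reaction terms or variable geometry one asks that the angles stay uniformly below $\pi/2$; see \cite{KK,BKKS}. For recent results under other sufficient conditions see \cite{DS,Mar}.

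Kar\'atson, Kov\'acs and Korotov \cite{KKK} proved DMPs for nonlinear problems on Riemannian manifolds with boundary, in any dimension $d$, assuming that a regular family of uniformly acute triangulations is given. They generated such meshes on some surfaces, and noted the difficulty of doing so in general. This leaves a basic question: \emph{on which manifolds can the hypothesis be met?}

Much is known for $d=2$. Polyhedral surfaces have acute triangulations \cite{BZ,Sar}, and so do closed Riemannian surfaces, by Colin de Verdi\`ere and Marin \cite{CM}; see \cite{GLM,Was} for refinements. For $d\ge4$, Kopczy\'nski, Pak and Przytycki \cite{KPP} showed that $\R^d$ has no uniformly acute triangulation; see also \cite{Kri} for $d\ge5$. For $d=3$, Eppstein, Sullivan and \"Ung\"or \cite{ESU} triangulated space and a slab acutely, and computer-assisted constructions exist for the cube and some other regular solids \cite{VHZG,KPP}. The recent theorem of Lotz \cite{Lot} dissects every Euclidean simplex into orthoschemes, but these have right angles and need not meet face to face. We know of no earlier existence theorem for acute triangulations of general three-manifolds or of general smooth domains in $\R^3$.

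In this paper the question is answered completely: \emph{a compact Riemannian manifold has a uniformly acute regular family of triangulations if and only if $d\le3$} (Theorem \ref{main}). The substance is the case $d=3$. No assumption is made on the topology, the curvature or the smooth boundary, and the angle bound is the same for all manifolds. The DMPs of \cite{KKK} thereby become available on every manifold of dimension two or three (Theorem \ref{dmp}).

The proof has two main steps. First, \emph{any} two acute meshes of a surface can be joined by an acute triangulation of a slab. This allows us to sweep through a manifold, remeshing as often as the geometry requires. Second, a concave edge of an advancing front can be rounded off by finitely many acute layers. This allows us to cut the manifold into balls and products. All numerical inequalities used can be checked by hand.

Several ingredients have a history. One of our layers has the combinatorics of the Frank--Kasper Z phase in Sullivan's layered description \cite{Sul}, whose periodic version was shown to be acute in \cite{ESU}. The other refines Edelsbrunner's decomposition of a union of balls \cite{Ede}; thin joins of small simplices also occur in \cite{Lot}. Planar meshes obtained by mapping an equilateral lattice, with vertices of degree five and seven inserted, are used in \cite{CM,Bis}. We control their element size by means of the dislocations familiar from crystallography.

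\section{Formulation of the problem}

\subsection{The nonlinear elliptic problem on a Riemannian manifold}

Let $S$ be a smooth compact connected Riemannian manifold of dimension $d\ge2$ with smooth, possibly empty, boundary. By Nash's theorem we may regard it as a submanifold of a Euclidean space. If $\partial S\ne\emptyset$, we consider, as in \cite{KKK},
\begin{equation}\label{bvp}
-\dv_S\bigl(b(x,u,\nabla_Su)\nabla_Su\bigr)+q(x,u)=f\quad\text{on }S,\qquad u=g\quad\text{on }\partial S .
\end{equation}
Put $\hat q(x,z)=q(x,z)-q(x,0)$ and $\hat f=f-q(\cdot,0)$.

\medskip\noindent\textbf{Assumptions.}
\begin{enumerate}
\item[(A1)] $p\ge2$, the functions $b,q,g$ are continuous, and $f\in L^{p'}(S)$.
\item[(A2)] $\mu_0+\mu_1|\xi|^{p-2}\le b(x,z,\xi)\le M_0+M_1|\xi|^{p-2}$ with positive constants.
\item[(A3)] $0\le\hat q(x,z)\le C(z_++z_+^{p_1-1})$, where $p_1\ge2$, and $p_1<2d/(d-p)$ if $d>p$.
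\end{enumerate}

\subsection{Computational scheme and acute families}

By a family of triangulations $\T_h$ of $S$ we mean simplicial complexes with vertices on $S$, each simplex being the convex hull of its vertices, together with homeomorphisms $\pi_h$ from the resulting polyhedra $S_h$ onto $S$. We require that $\pi_h$ fixes the vertices and is smooth on each simplex, and that its differential tends uniformly to the identity as $h\to0$.

\begin{definition}
The family is \emph{regular} if all $d$-simplices have diameter at most $Ch$ and volume at least $ch^d$, with $c,C>0$ independent of $h$. It is \emph{uniformly acute} if all dihedral angles are at most $\pi/2-\eta$, with $\eta>0$ independent of $h$.
\end{definition}

Let $\chi_i$ be the piecewise linear nodal basis functions. On a simplex, $\nabla\chi_i\cdot\nabla\chi_j=-\cos\alpha_{ij}/(h_ih_j)$, where $h_i,h_j$ are altitudes and $\alpha_{ij}$ is a dihedral angle. Thus a uniformly acute regular family satisfies
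\begin{equation}\label{sign}
\nabla\chi_i\cdot\nabla\chi_j\le-\sigma_0h^{-2}<0\qquad(i\ne j)
\end{equation}
on every simplex containing both nodes. Regularity and \eqref{sign} are the mesh hypotheses of \cite{KKK}.

The coefficients are transferred to $S_h$ by $\pi_h$. A finite element solution of \eqref{bvp} is a function $u_h=\sum u_j\chi_j$ that equals $g$ at the boundary nodes and satisfies, at every interior node,
\begin{equation}\label{fem}
\int_{S_h}\bigl(b(x,u_h,\nabla u_h)\nabla u_h\cdot\nabla\chi_i+\hat q(x,u_h)\chi_i\bigr)=\int_{S_h}\hat f\chi_i .
\end{equation}

\section{Construction of acute meshes}

\subsection{Preliminaries}

A tetrahedron is acute if and only if its inward face normals have pairwise negative inner products.

\begin{lemma}\label{crit}
(i) Let a point lie at height $H$ above an interior point of a triangle, whose distances from the sides are $t_1,t_2,t_3$. Let $A_k$ be the angle opposite side $k$. The resulting tetrahedron is acute if and only if $H^2\cos A_k>t_it_j$ whenever $\{i,j,k\}=\{1,2,3\}$.

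(ii) Let $M$ be an interior point of a segment $PP'$ that is perpendicular to the plane $MXY$. Then $PP'XY$ is acute if and only if the triangle $MXY$ is acute and its altitude $H$ from $M$ satisfies $H^2>|MP|\,|MP'|$.
\end{lemma}

\begin{proof}
Let $n_1,n_2,n_3$ be the inward unit normals of the triangle in its plane. In (i) the inward face normals are $(0,1)$ and $(Hn_i,-t_i)$. In (ii), if $n_3$ belongs to $XY$, they are $(n_1,0)$, $(n_2,0)$, $(n_3,-H/|MP|)$ and $(n_3,H/|MP'|)$.
\end{proof}

An \emph{acute filling} between given surface meshes is a complex of acute tetrahedra with two properties. Each triangle of the given meshes belongs to one tetrahedron, which lies on the side to be filled. Every other triangle belongs to exactly two tetrahedra, which lie on opposite sides of it. In a manifold, a small tetrahedron is specified by its vertices and is read in normal coordinates. That our fillings are triangulations will be verified once, in the proof of Theorem \ref{main}.

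A filling is \emph{controlled} by certain constants if its tetrahedra belong, up to congruence, to a compact set of nondegenerate acute tetrahedra depending only on these constants. We often use the following observation.
\begin{itemize}
\item[(S)] A controlled acute filling remains one if its vertices are moved by a sufficiently small distance and the metric is changed by a factor sufficiently close to $1$. The tolerance depends only on the controlling constants.
\end{itemize}

A closed surface is \emph{$\eps$-flat} if, after a $(1+\eps)$-bi-Lipschitz change of metric, its curvature is at most $\eps$ in modulus and its injectivity radius is at least $1/\eps$. \emph{Almost flat} means that $\eps$ is below a threshold depending on the constants already fixed. Graphs and meshes on such a surface have geodesic edges. On patches of bounded size, distances, midpoints and circumcentres converge to their planar counterparts as $\eps\to0$. By compactness and (S), it therefore suffices to check controlled local constructions in the plane.

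\subsection{Meshes on surfaces}

\subsubsection{Planar meshes with nearly equal edges}

Let $\zeta=e^{i\pi/3}$ and let $\Lambda=\mathbb Z+\zeta\mathbb Z$ carry its equilateral triangulation. A \emph{chart of width $\delta$} is a multivalued orientation preserving local diffeomorphism $w$ into $\mathbb C$ whose branches differ by symmetries of $\delta\Lambda$. It defines a mesh: pull back the lattice triangulation and straighten its edges. If $Dw$ is nearly constant across a triangle, then the sides of that triangle lie, up to a factor close to $1$, between $\delta$ times the two singular values of $(Dw)^{-1}$.

The \emph{ratio} of a triangle is the quotient of its longest and shortest sides. In the next two lemmas all bounds on lengths and ratios hold up to a factor $1+\eps$, where $\eps>0$ may be prescribed arbitrarily.

\begin{lemma}\label{disl}
Let $\beta\in\Lambda$, $|\beta|=1$, and let $J\subset(0,\infty)$ be a compact interval containing $[1,\frac65]$. For every $\sigma\in J$ there is a triangulation of the plane with sides in $J$ and ratios at most $\frac65$ which, outside a disc whose radius depends only on $J$ and $\eps$, is defined by the chart $y\mapsto y/\sigma+\frac{\beta}{2\pi}\arg y$ of width $1$.
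\end{lemma}

\begin{proof}
By rotation we may take $\beta=-1$. Put
\[
O=0,\quad Q=i,\quad X=0.96+0.72i,\quad u=0.6+0.8i,\quad v=1.12-0.27i,\quad z=0.5-1.08i,
\]
and let a prime denote reflection in the imaginary axis. Write $\langle u,v\rangle=\R_+u+\R_+v$. The triangle $OXQ$, the sets
\[
[Q,X]+\R_+u,\qquad X+\langle u,v\rangle,\qquad [O,X]+\R_+v,\qquad \langle v,z\rangle,
\]
their reflections, and the sectors $Q+\langle u,u'\rangle$ and $\langle z,z'\rangle$ tile the plane. Divide the unbounded pieces into the parallelograms spanned by their generators, and cut these along the shorter diagonals. Apart from $OQ$, which has length $1$, the edge vectors $e$ are, up to sign and reflection, those listed below. Each is assigned a unit vector $e^*\in\Lambda$.
\[
\begin{array}{lcc@{\qquad\quad}lcc}
\toprule
e&|e|&e^*&e&|e|&e^*\\ \midrule
X&1.2&\zeta& u-X+Q&1.138&\zeta^2\\
X-Q&1&1& v-X&1.003&\bar\zeta\\
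u&1&\zeta& u-v&1.190&\zeta^2\\
v&1.152&1& v-z&1.020&\zeta\\
z&1.190&\bar\zeta& u-u',\ z-z'&1.2,\ 1&1\\ \bottomrule
\end{array}
\]
In all cases $1\le|e|\le1.2$ and $e\cdot e^*>0.93$. Hence $e\cdot1.1e^*>1$, and every convex combination of $e$ and $1.1e^*$ has length in $[1,1.2]$.

The vectors $e^*$ sum to zero around every triangle other than $OXQ$ and $OX'Q$. Around $OXQX'$ they sum to $\zeta-1-1+\bar\zeta=-1$. Summing them along paths gives a multivalued map $w$ from the vertices to $\Lambda$ with period $-1$. For a distant vertex $P$, the equation $y-\frac1{2\pi}\arg y=w(P)$ therefore has a single-valued solution $y(P)$. The points $y(P)$ are the vertices of the mesh of this chart. They satisfy $|y(P)|\asymp|P|$, and their edge vectors are $e^*+O(1/|P|)$.

Move $P$ to $(1-\chi)P+1.1\chi\,y(P)$, where $\chi$ increases from $0$ to $1$ as a function of $\log|P|$, far from the origin and with very small slope. The new edge vectors are $(1-\chi)e+1.1\chi e^*$, up to arbitrarily small errors. No triangle degenerates during this motion, so we still have a triangulation. Farther out, change the factor $1.1$ to $\sigma$ in the same slow way.
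\end{proof}

Put $\lambda=1.135$. To an angle $\omega\in[\pi/2,\pi]$ assign $m=2$ if $\omega\le4\pi/5$ and $m=3$ otherwise, and let $\kappa=3\omega/(m\pi)$. Then $\frac34\le\kappa\le\frac65$.

\begin{lemma}\label{planar}
Let $P$ be a planar topological disc bounded by finitely many smooth sides, with corner angles in $[\pi/2,\pi]$. Let $J$ be the smallest interval containing $[1,\frac65]$ and the numbers $\lambda\kappa$ of all corners. Divide each side, of length $l$, into $n$ equal arcs, where $|n-l/(\lambda\delta)|\le2$. If $\delta$ is small, the inscribed polygon has a triangulation with no further boundary vertices, with sides in $\delta J$, and with ratios at most the largest of the numbers $\frac65$, $\kappa$, $1/\kappa$. The threshold for $\delta$ is uniform over compact families of such discs.
\end{lemma}

\begin{proof}
\emph{Step 1: corners and cone points.} At a corner, map the lattice sector $0\le\theta\le m\pi/3$ onto the sector of angle $\omega$ by
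\[
\Phi(se^{i\theta})=\lambda se^{i\Theta(\theta)}.
\]
Here $\Theta'=1$ near both ends, and $\Theta'$ lies between $1$ and $\kappa$ up to an arbitrarily small error. We have
\[
|\Phi(se^{i\theta})-\Phi(\tilde se^{i\tilde\theta})|^2=\lambda^2\Bigl((s-\tilde s)^2+4s\tilde s\sin^2\tfrac{\Theta(\theta)-\Theta(\tilde\theta)}2\Bigr),
\]
and $\sin kx/\sin x$ lies between $1$ and $k$ for $0<x\le\pi/6$, $0<k\le2$. So all edges of $\delta\Lambda$, including those at the tip, acquire lengths between $\lambda\delta$ and $\lambda\kappa\delta$. Orientations are preserved, as one sees by deforming $\Theta$ linearly to the identity.

Fix a small radius $s_0$ and $\nu\ll s_0$, both independent of $\delta$. On $s\le s_0+2\nu$ replace the modulus $\lambda s$ by $\lambda s+\lambda(\Theta'(\theta)-1)\psi(s)$. Here $\psi=0$ for $s\le s_0$, $0\le\psi'\le1$, and $\psi'=1$ for $s\ge s_0+\nu$. In polar frames,
\[
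D\Phi=\lambda\operatorname{diag}\bigl(1+(\Theta'-1)\psi',\,\Theta'\bigr)+O(\nu).
\]
Thus the length bounds persist, and for $s\ge s_0+\nu$ the differential is nearly a similarity with factor in $J$.

The same construction gives meshes near an interior point. Use either five lattice sectors, with $\Theta=6\theta/5$ and $1$ in place of $\lambda$, or seven, with $\Theta=6\theta/7$ and $7/6$ in place of $\lambda$. At both kinds of \emph{cone point} the sides lie in $[\delta,6\delta/5]$.

In a thin strip along each side of $P$ use the chart (arclength, distance)$/\lambda$. For a straight side it agrees with the corner chart. For a curved side, first compose $\Phi$ with a diffeomorphism, $C^1$-close to the identity, that takes the two rays to the sides preserving arclength. The charts then agree on the side and have nearly equal differentials, so they can be blended in a thin strip. A reparametrization of size $O(\delta)$ in $C^1$ puts the lattice points at the prescribed boundary vertices.

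\emph{Step 2: a field of frames.} We now have charts on a fixed neighbourhood $U$ of $\partial P$ and of the cone points. Near the inner rim of $U$, the matrix $F=(Dw)^{-1}$ is close to a similarity $\sigma e^{i\phi}$, with $\sigma\in J$ and $\phi$ defined modulo $\pi/3$. Around the two kinds of cone point, $\phi$ changes by $\pi/3$ and $-\pi/3$, respectively. Choose their number so that these changes add up to the change of $\phi$ along the rim near $\partial P$. Then $F$ extends to the rest of $P$ as a continuous field, defined modulo rotations by $\pi/3$, of matrices close to similarities with factors in $J$. We may choose this field with a modulus of continuity independent of $\delta$.

\emph{Step 3: integration of the field.} Cover the remaining region by a grid of equilateral triangles of side $N\delta$. We first fix $N$ large and then let $\delta\to0$. At a grid vertex $x$, let $w_x$ be the given chart if $x\in U$, and let $w_x(y)=F(x)^{-1}(y-x)$ otherwise.

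The covering radius of $\Lambda$ is $1/\sqrt3$. Hence for adjacent $x,x'$ some branch of $w_{x'}$ differs from $w_x$, on the nearby grid triangles, by at most $(1/\sqrt3+o(1))\delta$, and their differentials differ by $o(1)$. Blend the two along the edge $xx'$, in a strip of width $N\delta/100$. This changes the differential by $O(1/N)$.

We obtain a chart near the boundary of each grid triangle. Its period is a translation $\delta\beta$ with $\beta\in\Lambda$ and $|\beta|\le\sqrt3+o(1)$. So $\beta$ is a sum of at most two unit vectors $\beta_j\in\Lambda$. Choose points $y_j$ in the triangle at distance at least $N\delta/10$ from its sides and from each other. The function
\[
w_x(y)+\sum_j\frac{\delta\beta_j}{2\pi}\arg(y-y_j)
\]
has the correct period, and it differs from the chart in the strips by $O(\delta)$. Near $y_j$ it differs, up to a lattice translation, from $F(x)^{-1}(y-y_j)+\frac{\delta\beta_j}{2\pi}\arg(y-y_j)$ by a single-valued function of size $O(\delta)$. These differences have gradients $O(1/N)$ and can be cut off over distances comparable to $N\delta$. Finally insert at $y_j$ the mesh of Lemma \ref{disl}, scaled by $\delta$ and mapped by a linear map close to a rotation. It fits if $N$ is large. Grid triangles inside $U$ have period zero and are left unchanged.

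All mesh triangles are positively oriented and obey the stated bounds. The boundary is mapped homeomorphically, so they triangulate the polygon. The choices of Steps 1 and 2 serve, after small deformations, for all discs near $P$. This gives the uniformity.
\end{proof}

\subsubsection{Conforming meshes on almost flat surfaces}

A mesh is \emph{$\vr$-acute} if its edge lengths lie in $[\vr,1/\vr]$ and its angles are at most $\pi/2-\vr$. A graph on an $\eps$-flat surface is \emph{$\vr$-regular} if its edge lengths lie in $[\vr,1/\vr]$, disjoint edges are at least $\vr$ apart, and the angles between consecutive edges at each vertex lie in $[\vr,\pi+\eps]$. A mesh \emph{conforms} to a graph if the vertices of the graph are mesh vertices and its edges are unions of mesh edges.

For an acute mesh $T$, let $\Vor(T)$ be the graph joining the circumcentres of adjacent triangles. In the plane it is the Voronoi diagram, and its angles are the supplements of the angles of $T$. We write $T\succ T'$ if $T'$ conforms to $\Vor(T)$. A triangle is \emph{admissible} if its sides lie in $[1,1.24]$ and its ratio is at most $\frac65$.

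\begin{lemma}\label{surf}
Given $\vr,\eps'>0$, there are $\vr',\delta>0$ such that the following hold on every almost flat closed surface.
\begin{enumerate}
\item[(a)] Every $\vr$-regular graph, possibly empty, has a conforming $\vr'$-acute mesh.
\item[(b)] For any two $\vr$-regular graphs $\Gamma_1,\Gamma_2$ there is a $\vr'$-acute mesh $T$ such that both graphs $\Vor(T)\cup\Gamma_i$, with the crossings added as vertices, are $\vr'$-regular.
\item[(c)] Every $\vr$-acute mesh $T_1$ begins a chain $T_1\succ T_2\succ\dots\succ T_5$ of $\vr'$-acute meshes such that the triangles of $T_5$, scaled by $1/\delta$, are within $\eps'$ of admissible ones.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (a) when the faces of the graph have bounded diameter. They are then arbitrarily close to convex planar polygons from a compact family. Remove discs of a fixed small radius about all vertices. What remains of each face is a disc whose corners are right angles. Apply Lemma \ref{planar} to all these discs with one common small width, using the same subdivision on shared sides. The resulting ratios are at most $\frac43(1+\eps)<\sqrt2$, so the triangles are uniformly acute. Join the vertices on each small circle to its centre. This adds acute isosceles triangles from a compact family.

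The Delaunay triangulation of a maximal $1$-separated set is a regular graph with bounded faces; see \cite{DZM} for its existence on a sufficiently flat surface. Hence there is a $\vr_0$-acute mesh with an absolute constant $\vr_0$.

(b) Move the vertices of this mesh independently and uniformly in discs so small that the mesh $T$ obtained is always $\vr_0/2$-acute. Call an edge of $\Vor(T)$ bad if one of its ends is within $c$ of $\Gamma_1\cup\Gamma_2$, or if it passes within $c$ of a vertex of $\Gamma_1$ or $\Gamma_2$. The edge depends on four vertices. In the plane, translating these four translates the edge, and only boundedly many edges of the $\Gamma_i$ are nearby. By Fubini's theorem it is bad with probability $O(c)$, and the same holds on a sufficiently flat surface.

Each of these events is independent of the family of all but boundedly many others. For a small fixed $c$, the Lov\'asz local lemma \cite{EL} gives a choice with no bad edge. Then the crossing angles, and the distances between crossings and vertices, are bounded below.

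For general $\Gamma$, statement (a) follows by applying the first case to $\Vor(T)\cup\Gamma$, whose faces are bounded.

(c) Obtain $T_{j+1}$ by applying Lemma \ref{planar}, with a common width, to the faces of $\Vor(T_j)$. A triangle of ratio at most $k<\sqrt2$ has its angles between $2\arcsin\frac1{2k}$ and $2\arcsin\frac k2$. Taking supplements, we find successively, up to arbitrarily small errors:
\[
\begin{array}{cccc}
\toprule
\text{mesh}&\text{range of the }\kappa\text{ used}&\text{ratio at most}&\text{angles}\\ \midrule
T_2&[0.75,\,1.2]&4/3&[44.0^\circ,\,83.7^\circ]\\
T_3&[0.802,\,1.134]&5/4&[47.1^\circ,\,77.4^\circ]\\
T_4&[0.855,\,1.108]&6/5&[49.2^\circ,\,73.8^\circ]\\
T_5&[0.885,\,1.090]&6/5&[49.2^\circ,\,73.8^\circ]\\ \bottomrule
\end{array}
\]
In the last step $\lambda\kappa\in[1.004,1.238]$, so $J\subset[1,1.24]$.
\end{proof}

\subsection{Layers of acute tetrahedra}

\subsubsection{A layer with the same mesh on both sides}

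\begin{lemma}\label{Z}
Let $T$ be a planar mesh of admissible triangles. There is an acute filling, controlled by absolute constants, between $T\times\{0\}$ and $T\times\{2.74\}$.
\end{lemma}

\begin{proof}
Put $a=0.82$, $c=0.25$ and $e=0.55$. Place a point $F$ at height $a$ above each circumcentre, a point $v^+$ at height $a+e-c$ above each vertex $v$, and a point $E$ at height $a+e$ above each edge midpoint. Reflect in the plane at height $a+e$, and let $v^{++}$ be the image of $v^+$.

The filling consists of the following tetrahedra and their reflections. In types 2--4, $F$ and $F'$ belong to the two triangles at an edge $vv'$, and $E$ belongs to that edge. In the other types all points belong to one triangle, and in types 5 and 7 the points $E,E'$ belong to its two edges at $v$. We write $A,B,C$ for the angles of a triangle, in any order, and $r$ for its circumradius. Further, $s=r\sin A$ is half of a side and $t=r\cos A$ is the distance from that side to the circumcentre.
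\[
\begin{array}{cll}
\toprule
\text{type}&\text{vertices}&\text{sufficient conditions for acuteness}\\ \midrule
1&v\,v'v''F&a^2>r^2\cos A\cos B/\cos C\\
2&v\,v'FF'&a>s,\quad a>t\\
3&v\,v^+FF'&a(e-c)<s^2,\quad t<s\\
4&v^+EFF'&c(e-c)<s^2,\quad e^2>t^2+c^2t^2/s^2\\
5&v^+EE'F&\text{\eqref{five} below}\\
6&EE'E''F&e^2>r^2\cos A\cos B\cos C\\
7&v^+v^{++}EE'&c<r\sin B\sin C\\ \bottomrule
\end{array}
\]
The faces $vv'F$, $vFF'$, $v^+FF'$, $v^+EF$, $EE'F$ and $v^+EE'$ separate the types $(1,2)$, $(2,3)$, $(3,4)$, $(4,5)$, $(5,6)$ and $(5,7)$, respectively, the first type lying below and the second above. The face $EE'E''$ lies in the mirror plane. The vertical faces $vv^+F$, $EFF'$ and $v^+v^{++}E$ each separate two tetrahedra of the same type. So we have a filling.

The conditions for types 1 and 6 come from Lemma \ref{crit}(i). For type 6 note that the circumcentre has distance $r\cos B\cos C$ from the midline parallel to the side opposite $A$. The conditions for types 2--4 come from Lemma \ref{crit}(ii) with $PP'=FF'$. The altitudes there are $a$, $s$ and $es/\sqrt{s^2+c^2}$, and we require each to exceed $t$ for both triangles. For type 7 take $PP'=v^+v^{++}$.

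An admissible triangle satisfies
\[
0.28\le\cos A\le\tfrac{47}{72},\quad \tfrac13\le r^2\le\tfrac{1.24^2}{3}<0.513,\quad 0.5\le s\le0.62,\quad t^2<0.219,\quad t^2/s^2<0.743 .
\]
Since $\cos A\cos B\le(1-\cos C)/2$, the right-hand side for type 1 is less than $0.513\cdot\frac97<0.66<a^2$. Type 2 is clear. For type 3 we have $a(e-c)=0.246<0.25$. For type 4 we have $c(e-c)=0.075$ and $0.219+0.743c^2<0.27<e^2$. Type 6 follows from $\cos A\cos B\cos C\le\frac18$, and type 7 from $r\sin B\sin C\ge0.5\cdot0.75$.

It remains to treat type 5. Let $A$ be the angle at $v$, and put
\[
h_1=r\sin B\sin C,\quad h_2=r\cos B\cos C,\quad k=\frac{\sin B}{\sin C},\quad l=\frac{\cos B}{\cos C}.
\]
The four faces are graphs of affine functions. Let $n$ be the horizontal unit normal of $EE'$ pointing away from $v$. The two upper faces have gradients
\[
G_1=\frac{c}{h_1}\,n,\qquad G_2=-\frac e{h_2}\,n .
\]
Let $u_1,u_2$ be the unit directions from $v$ of the sides opposite $C$ and $B$, and let $m_1,m_2$ be their inward unit normals. The two lower faces have gradients
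\[
g_1=\frac{c\,u_1}{r\sin C}-\frac{e\,m_1}{r\cos C},\qquad g_2=\frac{c\,u_2}{r\sin B}-\frac{e\,m_2}{r\cos B}.
\]
The outward normals are $(-G_i,1)$ and $(g_j,-1)$. Hence acuteness means
\[
G_1\cdot G_2<-1,\qquad g_1\cdot g_2<-1,\qquad G_i\cdot g_j>-1 .
\]
Now $G_1\cdot G_2=-ce/(h_1h_2)$ and $n\cdot g_1=(ck-el)/r$. Since $c\le e$, also
\[
h_1h_2\,g_1\cdot g_2=\cos A\,(c^2\cos B\cos C-e^2\sin B\sin C)-ce\sin^2A\le-ce .
\]
It is therefore enough to prove, for both orders of $B$ and $C$, that
\begin{equation}\label{five}
ce>h_1h_2,\qquad ce\,l-c^2k<rh_1,\qquad ce\,k-e^2l<rh_2 .
\end{equation}
We have $\frac56\le k\le\frac65$. The identity $l^2=k^2+(1-k^2)/\cos^2C$ then gives $l\le\frac{15}7$, and by symmetry $l\ge\frac7{15}$. Consequently,
\begin{gather*}
h_1h_2\le r^2/4<0.129<0.1375=ce,\\
ce\,l-c^2k<0.243<0.25\le rh_1,\qquad ce\,k-e^2l<0.024<0.28^2/3\le rh_2 .
\end{gather*}
This proves \eqref{five}. The admissible triangles form a compact set, so the filling is controlled.
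\end{proof}

\subsubsection{Layers formed by balls}

Suppose that each vertex $v$ of a mesh $T$ is the centre of a sphere. Suppose that the three spheres of each triangle $\tau$ meet in a point $c_\tau$ on the side to be filled. For each edge $vv'$, join the points $c_\tau$ of its two triangles by an arc of the circle common to the spheres of $v$ and $v'$. In our applications these arcs bound a \emph{cell} on each sphere, and the cells form the outer surface of the union of the balls. Given a triangulation $T'$ of the cells, the \emph{ball layer} consists of the following tetrahedra:
\begin{enumerate}
\item[(I)] the cone from $c_\tau$ over $\tau$;
\item[(II)] $vv'xx'$, where $xx'$ is an edge of $T'$ with both ends consecutive on the arc of $vv'$;
\item[(III)] the cone from $v$ over a triangle of $T'$ in the cell of $v$.
\end{enumerate}

\begin{lemma}\label{ball}
Let $T\succ T'$ be planar $\vr$-acute meshes. Lift each vertex $x$ of $T'$ to the height $\sqrt{R^2-d(x)^2}=R-O(1/R)$, where $d(x)$ is its distance from the nearest vertex of $T$. If $R\ge R_0(\vr)$, the ball layer is an acute filling, controlled by $\vr$ and $R$, between $T$ and the lifted mesh.
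\end{lemma}

\begin{proof}
All spheres have radius $R$, and their cells lie above the Voronoi cells of $T$. For large $R$ the lifted triangles are uniformly acute. In types (I) and (III) the apex lies above the circumcentre of a uniformly acute triangle of bounded size, at a height tending to infinity with $R$. So Lemma \ref{crit}(i) applies.

In type (II), the bisecting plane of $xx'$ contains $v$ and $v'$. They form an acute isosceles triangle of large altitude with the midpoint of $xx'$. So Lemma \ref{crit}(ii) applies.

The tetrahedra at an edge $vv'$ follow one another by rotation about it. The plane $vxx'$ of a face of type (II) separates $v'$ from the adjacent triangle in the cell of $v$. The tetrahedra of type (III) at $v$ are cones over nonoverlapping triangles. Hence we have a filling.
\end{proof}

\subsubsection{Joining two arbitrary meshes}

\begin{proposition}\label{slab}
For every $\vr>0$ there is $L>0$ with the following property. If $T^-$ and $T^+$ are any $\vr$-acute meshes of an almost flat closed surface $\Sigma$, then $\Sigma\times[0,L]$ has an acute filling, controlled by $\vr$, between $T^-\times\{0\}$ and $T^+\times\{L\}$.
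\end{proposition}

\begin{proof}
Apply Lemma \ref{surf}(b) to $\Vor(T^-)$ and $\Vor(T^+)$, obtaining a mesh $T$. By (a) there is a mesh $T_1$ with both $T^-\succ T_1$ and $T\succ T_1$. Continue it by (c) to $T_1\succ\dots\succ T_5$, with $\eps'$ below the tolerance of Lemma \ref{Z}. We stack eleven layers according to the scheme
\[
T^-\succ T_1\succ\dots\succ T_5\ \ \big|\ \ T_5\prec\dots\prec T_1\prec T .
\]
The middle layer is that of Lemma \ref{Z}, suitably scaled. The others are ball layers, the last five being upside down. Both layers whose finer mesh is $T_j$ have radius and nominal thickness $R_j$.

In such a layer the vertices of $T_j$ are displaced from their nominal level by $O(1/R_j)$, whereas the next layer towards the middle was built on a level copy of $T_j$. Choose $R_5$ so large that this displacement is within the tolerance (S) of the middle layer. Then choose $R_4$ so large that it is within the tolerance of the layers of radius $R_5$, and continue in this way to $R_1$. All layers now fit together and remain acute, and all constants depend only on $\vr$.

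Join $T$ to $T^+$ in the same manner. The flatness threshold for $\Sigma$ is chosen last.
\end{proof}

\subsection{Layers in a three-manifold}

From now on let $d=3$, and let $S^\delta$ denote $S$ with all lengths divided by a new small parameter $\delta$. This parameter is always chosen after all other constants. As $\delta\to0$, balls of any fixed radius in $S^\delta$ become Euclidean.

\subsubsection{Product regions}

\begin{lemma}\label{prod}
For every $\vr>0$ and every sufficiently large $D\ge D_0(\vr)$ the following holds. Let $W\subset S^\delta$ be compact, and let $\varphi_0:W\to[0,m]$, $m>2D$, be smooth with $\partial W=\varphi_0^{-1}\{0,m\}$. Assume that
\begin{enumerate}
\item[(i)] $|\nabla\varphi_0|\ge1/K$, and the derivatives of $\varphi_0$ of orders one to four are bounded by $K$;
\item[(ii)] on the collars $\{\varphi_0\le D\}$ and $\{\varphi_0\ge m-D\}$ we have $|\nabla\varphi_0|=1$, and the level surfaces have principal curvatures at most $1/D$ in modulus.
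\end{enumerate}
Then, for small $\delta$, every $\vr$-acute mesh of $\partial W$ bounds an acute filling of $W$. The shapes of its tetrahedra are controlled by $\vr$ alone, and their diameters lie between $c(\vr,K)>0$ and $C(\vr)$. The tetrahedra touching $\partial W$ are controlled by $\vr$ in size as well.
\end{lemma}

\begin{proof}
Take $L$ from Proposition \ref{slab} for the constant $\frac12\min(\vr,\vr_0)$. Let $\sigma:[0,m]\to[\sigma_*,1]$ be smooth, equal to $1$ within distance $D/4$ of the ends, equal to a small constant $\sigma_*$ on $[D,m-D]$, and such that $|\sigma'|\le2/D$. Put
\[
\varphi=\int_0^{\varphi_0}\frac{dt}{\sigma(t)},
\]
and multiply the metric tensor by $|\nabla\varphi|^2$. Along the gradient lines of $\varphi$, the new metric takes the form $d\varphi^2+G_\varphi$.

In the collars the relative rate of change of $G_\varphi$ is $O(1/D)$, and the level surfaces are $O(1/D)$-flat. Between the collars both bounds are $C(K)\sigma_*$. The same bounds hold for the gradient of $\log|\nabla\varphi|$ in the new metric. Take $D$ large in terms of $\vr$, and then $\sigma_*$ small in terms of $\vr$ and $K$. Adjust $\sigma_*$ so that $\max\varphi$ is a multiple of $L$.

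Put a $\vr_0$-acute mesh, with respect to the new metric, on each interior level $\varphi=kL$. The region between consecutive levels is as close to a metric product as we wish, so Proposition \ref{slab} and (S) fill it. The conformal factor is nearly constant on each tetrahedron. Returning to the original metric therefore changes the shapes arbitrarily little, and multiplies the sizes by about $\sigma/|\nabla\varphi_0|$. This factor lies in $[\sigma_*/K,1]$ if $\sigma_*\le1/K$.
\end{proof}

\subsubsection{Rounding concave edges}\label{walls}

We cut $S$ along fixed smooth surfaces, called \emph{walls}. Take a handle decomposition of $S$ built on a collar of $\partial S$. Take two parallel copies of the surface that separates the handles of index at most $1$ from the others. On the lower side add the cocore discs of the $1$-handles, and on the upper side the core discs of the $2$-handles. We choose the discs disjoint and orthogonal to the surfaces along their boundary circles. Finally add a copy of $\partial S$ inside the collar.

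The resulting pieces are of two kinds. The \emph{smooth pieces} are the product between the two parallel surfaces and the products adjacent to $\partial S$. Each of the \emph{remaining pieces} is a ball or a product. One of its boundary components, which we call $\Sigma_0$, may have right-angled edges along disjoint circles. We call concave edges of a front \emph{creases}.

Near a crease of $\Sigma_0$ use the distances $x,y$ from the two walls, together with arclength along the circle, as coordinates. Elsewhere near a wall use normal coordinates. Within any fixed distance of $\Sigma_0$ in $S^\delta$, the metric then differs by $o(1)$ from a product: a quadrant times a circle near the creases, and a wall times an interval elsewhere. By (S) we may work in this product metric. Put $\theta_j=(3/4)^j\pi/2$.

\begin{lemma}\label{crease}
There is an absolute constant $\vr_1>0$ with the following property. Let $n\ge1$ and $\eps>0$. There are acute meshes on the two parallel surfaces and on the discs, matching along the circles, and in each remaining piece there is an acute filling from the mesh of $\Sigma_0$ to a mesh $T_n$. These meshes and fillings are controlled by $n$ and $\eps$. In a unit of length depending only on $n$ and $\eps$:
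\begin{enumerate}
\item[(i)] $T_n$ is obtained from a $\vr_1$-acute mesh of a surface $\Sigma_n$ by moving its vertices by at most $\eps$;
\item[(ii)] $\Sigma_n$ is parallel to the walls, except near the original creases, where it is the product of the circle and a plane curve $\gamma_n$ independent of $\delta$;
\item[(iii)] the corners of $\gamma_n$ are at least $1/\eps$ apart and have angle $\pi-\theta_n$ on the unfilled side, and between them the curvature is at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $n$ ball layers. Layer $j$ starts from a surface $\Sigma_j$ with creases of angle $\pi-\theta_j$, and replaces each crease by two of angle $\pi-\theta_{j+1}$. It has its own unit of length $\ell_j$ and a large parameter $w_j$. The parameters are fixed in the order $w_{n-1},\dots,w_0$, each sufficiently large in terms of those already fixed. The creases do not affect the intrinsic geometry of $\Sigma_j$, so Lemma \ref{surf} applies to this surface. We work in the unit $\ell_j$ and write $w=w_j$, $\theta=\theta_j$.

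\emph{Step 1: the mesh $T_j$.} Suppose that $\Sigma_j$ carries a graph $\Gamma_j$ with the following properties. It contains the creases, and its other edges meet them orthogonally. Its angles lie between $\pi/3$ and $\pi+o(1)$. Its edge lengths, and the distances between its disjoint edges, are at least $w^2$. For $j=0$ we take $\ell_0=1$ and let $\Gamma_0$ consist of the creases.

Divide the creases further into edges with lengths in $[1,2]$, and denote their vertices by $v$. Add the two parallels at distance $w$ from each crease, and mark on them the points opposite the midpoints of these edges. After subdivision of long edges we have a regular graph with an absolute constant. By Lemma \ref{surf}(a) it has a conforming mesh, again acute with an absolute constant.

Discard the triangles between each crease and its parallels. Move every mesh vertex $s$ of a parallel towards the crease until its distance from the nearest $v$ is exactly $w$. The displacement is $O(1/w)$, and it vanishes on the edges of $\Gamma_j$. The marked points are at distance $w$ from two vertices $v,v'$. Fill the strips with the isosceles triangles $vss'$ and $vv's$. This gives an acute mesh $T_j$ conforming to $\Gamma_j$. For $j=0$ we do this on each wall, regarding a disc as half of its double, and we use the same vertices $v$ on all three sheets at a circle.

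\emph{Step 2: the spheres.} On the scale of layer $j$, the surface $\Sigma_j$ is as close as we wish to a plane or to two half-planes. This is ensured by the choice of $w_{j-1}$ if $j\ge1$, and of $\delta$ if $j=0$. We compute in these models.

In the cross-section of a crease, let $V$ be the corner and let $P$ be the point at distance $w$ from $V$ on one side. On $VP$ erect, towards the unfilled region, the acute triangle $VPC$ with angles
\begin{equation}\label{tri}
\frac\pi2-\frac{5\theta}8\ \text{ at }V,\qquad \frac\pi2-\frac\theta8\ \text{ at }P,\qquad \frac{3\theta}4\ \text{ at }C .
\end{equation}
Let $VP'C'$ be its mirror image on the other side. The angle $CVC'$ equals $\theta/4$. The foot of $C$ on $VP$ has distance $\tau w$ from $V$, where $\frac56\le\tau<1$.

Give the crease vertices the radius $|VC|$, and all other vertices the radius $R=|PC|$. Let $\Sigma_{j+1}$ be parallel to $\Sigma_j$ at distance $R$ outside the strips. Across the strips let its cross-section consist of three arcs: an arc of angle $\theta/8$ about $P$ ending at $C$, the arc $CC'$ about $V$, and the mirror image of the first arc. By \eqref{tri}, the new creases at $C$ and $C'$ have angle $\pi-3\theta/4$.

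\emph{Step 3: the cells.} Let $w\to\infty$. Over the triangles outside the strips, the points and arcs of the ball layer are those of Lemma \ref{ball}. For a strip triangle, the common point of its three spheres is within $o(1)$ of the new crease through $C$. If $z$ is the coordinate along the crease, this point has coordinate
\[
z_v+\tau\Bigl(\frac{z_s+z_{s'}}2-z_v\Bigr)+o(1)\quad\text{for }vss',\qquad z_s\quad\text{for }vv's .
\]
So these points occur in the same order as the triangles, and their spacings are bounded above and below by absolute constants.

The arc of an edge $vs$ joins two consecutive such points, along the new crease. The arc of $vv'$ lies in the bisecting plane of $vv'$ and crosses the cylinder about $V$. The arc of $ss'$ lies in the bisecting plane of $ss'$, which contains $v$. It crosses the cylinder about $P$ and ends above the circumcentre of the other triangle at $ss'$. The arcs of the last two kinds become locally straight and orthogonal to the new creases. The distances between consecutive ones are bounded above and below by absolute constants.

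Thus the cells are either nearly flat Voronoi cells or long strips of bounded width. They lie on spheres whose radii are at least a constant times $w$. Hence they approach $\Sigma_{j+1}$ uniformly, together with their tangent planes. Subdivide the long arcs into pieces of length about $1$. We obtain a geodesic graph $\Gamma_{j+1}$ on $\Sigma_{j+1}$, and a homeomorphism from $\Sigma_{j+1}$ onto the union of the cells that moves points by $o(1)$ and takes $\Gamma_{j+1}$ to the arcs. The graph contains the new creases and can be taken to meet them orthogonally. It is $\vr_2$-regular with an absolute constant $\vr_2$, and its angles are at least $\pi/2-o(1)$.

If $j+1<n$, put $\ell_{j+1}=\vr_2\ell_j/w_{j+1}^2$ and construct $T_{j+1}$ by Step 1. If $j+1=n$, keep the unit $\ell_j$ and take a conforming mesh from Lemma \ref{surf}(a). It is $\vr_1$-acute with an absolute constant $\vr_1$. In both cases transfer the vertices to the cells by the homeomorphism. The triangles of $T_{j+1}$ belong to a compact set of acute triangles that does not depend on $w=w_j$, so they remain uniformly acute.

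\emph{Step 4: acuteness.} The proof of Lemma \ref{ball} applies to all tetrahedra of type (III), and to those of types (I) and (II) that involve only equal radii. There remain the cones over strip triangles and the tetrahedra $vsxx'$. Each of these has an edge of bounded length, namely $ss'$, $vv'$ or $xx'$, whose bisecting plane contains the other two vertices. The triangle formed by these two vertices and the midpoint, scaled by $1/w$, tends to the acute triangle \eqref{tri}. By Lemma \ref{crit}(ii), these tetrahedra are acute for large $w$.

Adjacent tetrahedra lie on opposite sides of their common faces as in Lemma \ref{ball}. For the edges $vs$ this is seen in the cross-section: the line $VC$ separates $P$ from the arc about $V$, and the line $PC$ separates $V$ from the arc about $P$.

Finally, take $w_j$ so large that the displacement of $T_{j+1}$ in Step 3 is within the tolerance (S) of layer $j+1$, or is less than $\eps$ if $j=n-1$. The arcs introduced in Step 2 have radii and lengths tending to infinity with $w$, which gives (iii).
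\end{proof}

\section{Acute families and discrete maximum principles}

\subsection{The main results}

\begin{theorem}[Existence of acute families]\label{main}
Let $S$ be a smooth compact Riemannian manifold of dimension $d\ge2$, with or without boundary.
\begin{enumerate}
\item[(1)] If $d\le3$, then $S$ has a regular family of triangulations $\T_h$, defined for all small $h$, with all dihedral angles at most $\pi/2-\eta$. Here $\eta>0$ is an absolute constant.
\item[(2)] If $d=3$, then every uniformly acute regular family of triangulations of $\partial S$ is, for small $h$, the boundary of a uniformly acute regular family of triangulations of $S$.
\item[(3)] If $d\ge4$, then $S$ has no uniformly acute regular family.
\end{enumerate}
\end{theorem}

\begin{proof}
Let first $d=3$, and cut $S^\delta$ as in Subsection \ref{walls}.

\emph{Step 1: smooth fronts.} Let $\vr=\frac12\min(\vr_0,\vr_1)$, and fix a large $D$ as in Lemma \ref{prod}. Apply Lemma \ref{crease} and use its final unit of length. Smooth $\gamma_n$, rounding each corner within distance $\theta_n^{-1/2}$. This moves points by $O(\theta_n^{1/2})$ and gives a curve $\gamma$ of curvature $O(\theta_n^{3/2}+\eps)$.

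Since $\vr$ is absolute, we can fix $n$ large and then $\eps$ small, both absolute, so that three things hold. The curve $\gamma$ has curvature at most $1/(4D)$ and an embedded collar of width $D$. The mesh $T_n$ becomes a $\vr$-acute mesh on the smoothed surface. The total displacement of its vertices is within the tolerance (S) of the boundary tetrahedra of Lemma \ref{prod}. It now suffices to fill the region beyond the smoothed surface.

\emph{Step 2: a function on each remaining piece.} Let $f_0(x,y)$ be smooth, positive and homogeneous of degree one in the open quadrant, and equal to $\min(x,y)$ unless $\frac12<x/y<2$. By Euler's identity its gradient does not vanish. In the unscaled piece, define a function $f$ to be $f_0$ near the creases and the distance from the wall near the rest of $\Sigma_0$. Its small positive level surfaces are smooth roundings of $\Sigma_0$.

If the piece is a product, extend $f$ without critical points to the other boundary component. If it is a ball, extend $f$ without critical points to the complement of an interior point. In both cases let $f$ be a constant minus the distance near the far end.

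After rescaling both $f$ and the metric, condition (i) of Lemma \ref{prod} holds uniformly in $\delta$, at any fixed positive distance from the creases and from the interior point. Outside a compact set, the parallels of $\gamma$ at distances $t\in[0,D]$ coincide with level curves $f_0=t_0+t$. Hence a compactly supported diffeomorphism of the open quadrant, independent of $\delta$, takes the former to the latter. Compose $f$ with it and subtract $t_0$. In a ball, stop at the sphere of radius $2D$ about the interior point.

The resulting function $\varphi_0$ satisfies the hypotheses of Lemma \ref{prod}, up to a change of metric by a factor $1+o(1)$, with $K$ independent of $\delta$. Put a $\vr_0$-acute mesh on the far end and fill. In a ball, finish by coning the mesh of the sphere to its centre. These cones are acute by Lemma \ref{crit}(i), because $D$ is large.

\emph{Step 3: the smooth pieces.} Put a $\vr_0$-acute mesh on $\partial S^\delta$. Every boundary component of a smooth piece now carries a mesh that is acute with some absolute constant. Such a piece has a fixed function without critical points that is constant on both ends and has unit gradient near them. After rescaling, it satisfies the hypotheses of Lemma \ref{prod} for any given $D$, once $\delta$ is small. So these pieces can be filled as well.

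Altogether we have an acute filling of $S$. Its shapes belong to an absolute compact set. Its diameters, in the original metric, lie between $c(S)\delta$ and $C\delta$. Set $\delta=h$. Passing from normal coordinates to straight simplices in the ambient space changes the lengths by factors $1+O(h)$. The required angle and volume bounds follow.

\emph{Step 4: the filling is a triangulation.} Choose an auxiliary smooth metric on the double of $S$ for which $\partial S$ is totally geodesic. Let $\pi_h$ send the point of a simplex with given barycentric coordinates to the corresponding Riemannian centre of mass of its vertices \cite{Kar,DVW}. These maps agree on common faces. They take simplices into $S$ and boundary triangles into $\partial S$. On uniformly nondegenerate simplices of diameter $O(h)$, they are smooth embeddings whose differentials are within $O(h)$ of the identity.

Each interior triangle has its two tetrahedra on opposite sides. Hence the number of preimages of a point does not change when the point crosses the image of a triangle in the interior of $S$. The images of the edges have codimension two, so this number is the same for all generic points. Near the centre of a ball from Step 2 only the final cones are present, and there the number is one. In particular $\pi_h$ is onto.

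The same count, applied to the simplices containing a given point of $S_h$, shows that every neighbourhood of that point covers a neighbourhood of its image in $S$. If two points had the same image, nearby generic points would therefore have two preimages. So $\pi_h$ is a homeomorphism. This proves (1) for $d=3$.

For (2), use the given boundary mesh in Step 3. Only the constants for the pieces adjacent to $\partial S$ change. For $d=2$, apply Lemma \ref{surf}(a) to the rescaled double of $S$, with $\partial S$ as the graph. This curve is geodesic after a change of metric by a factor $1+o(1)$. Then argue as in Step 4.

(3) Suppose that such a family exists. Rescale it by $1/h$ about an interior point. By regularity, a subsequence converges on compact sets to a face-to-face triangulation of the tangent space $\R^d$ with all dihedral angles at most $\pi/2-\eta$. By \cite{KPP}, $\R^4$ has no triangulation with dihedral angles bounded above away from $\pi/2$, and $\R^d$ has no acute triangulation at all for $d\ge5$. This is a contradiction.
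\end{proof}

By \eqref{sign}, the meshes of Theorem \ref{main} meet the hypotheses of \cite{KKK}, where the passage from these hypotheses to a DMP was made. We include a short direct proof for completeness.

\begin{theorem}[Discrete maximum principle]\label{dmp}
Let $d\le3$ and $\partial S\ne\emptyset$, and let $\T_h$ be a family from Theorem \ref{main}. It is independent of the coefficients and the data. Under (A1)--(A3), every solution $u_h$ of \eqref{fem} has the following properties.
\begin{enumerate}
\item[(1)] If $\hat f\le0$, then $\max_{S_h}u_h=\max_{\partial S_h}u_h$. In particular, \eqref{mp} holds for $u_h$.
\item[(2)] If $\hat f\ge0$ and $h$ is sufficiently small, then $\min_{S_h}u_h\ge\min\{0,\min_{\partial S_h}u_h\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For neighbouring nodes put $a_{ij}=-\int_{S_h}b\,\nabla\chi_i\cdot\nabla\chi_j$. By \eqref{sign}, $a_{ij}\ge ch^{d-2}$. Equation \eqref{fem} reads
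\begin{equation}\label{node}
\sum_ja_{ij}(u_i-u_j)+\int_{S_h}\hat q(x,u_h)\chi_i=\int_{S_h}\hat f\chi_i .
\end{equation}

(1) If the maximum is attained at an interior node $i$, then all terms on the left are nonnegative, and so they vanish. Hence all neighbours of $i$ attain the maximum too. By connectedness, some boundary node does.

(2) Let $M=\max\{0,\max_{\partial S}g\}$ and $v=\sum_j(u_j-M)_+\chi_j$. On each simplex,
\[
\nabla u_h\cdot\nabla v=\sum_{i<j}(-\nabla\chi_i\cdot\nabla\chi_j)(u_i-u_j)(v_i-v_j)\ge|\nabla v|^2,
\]
and similarly $|\nabla u_h|\ge|\nabla v|$. Testing \eqref{fem} with $v$ gives $\mu_1\|\nabla v\|_p^p\le\|\hat f\|_{p'}\|v\|_p$. Thus $v$ is bounded in $W^{1,p}$ uniformly in $h$.

By (A3) there is a finite $r>d(p_1-2)/2$ with $W^{1,p}\subset L^r$. The inverse inequality gives $\|v\|_\infty\le Ch^{-d/r}$. Therefore $\hat q(x,u_h)\le o(h^{-2})\,(u_h)_+$.

Suppose that a negative minimum is attained at an interior node $i$, and let $E$ be the largest of the numbers $u_j-u_i$ over its neighbours. Then $(u_h)_+\le E$ on the support of $\chi_i$, and \eqref{node} yields $ch^{d-2}E\le o(h^{d-2})E$. So $E=0$ for small $h$, and the minimum propagates to the boundary as before.
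\end{proof}

\subsection{Examples}

\begin{enumerate}
\item[(i)] \emph{Smooth domains.} Every bounded smooth domain in $\R^3$ has a uniformly acute regular family of inscribed tetrahedral meshes. A uniformly acute surface mesh may be prescribed in advance.

\item[(ii)] \emph{Anisotropic diffusion.} Let $A(x)$ be a smooth symmetric positive definite matrix field on the closure of such a domain. Apply Theorem \ref{main} to the metric $A^{-1}$, and take the straight tetrahedra of $\R^3$ with the same vertices. Freezing the metric at a point of a tetrahedron changes its edge lengths by factors $1+O(h)$. Hence $A(x)\nabla\chi_i\cdot\nabla\chi_j\le-ch^{-2}$ throughout each element, for $i\ne j$. The proof of Theorem \ref{dmp} then applies to
\[
-\dv\bigl(b(x,u,\nabla u)A(x)\nabla u\bigr)+q(x,u)=f,
\]
however strong the anisotropy is and however its principal directions rotate.

\item[(iii)] \emph{Constant curvature.} In a closed hyperbolic, flat or spherical three-manifold, Step 4 of the proof of Theorem \ref{main} also applies to the geodesic convex hulls of the vertices. Thus every such manifold has arbitrarily fine triangulations by acute tetrahedra with totally geodesic faces.
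\end{enumerate}

\begin{remark}
Theorem \ref{main} is an existence result. The nested choices of scale make $\eta$ very small and the number of elements large, and we do not propose the construction as a practical mesh generator. The best value of $\eta$ remains unknown. Part (3) shows that for $d\ge4$ a DMP must rest on something other than uniform acuteness; it does not exclude a DMP there.
\end{remark}

\end{document}
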